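\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[Einstein manifolds with bounded curvature]{High-dimensional Einstein manifolds with bounded curvature and large volume are round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Which hypotheses single out the round sphere among Einstein manifolds? Since the work of M.~Berger \cite{Berger}, most answers have involved a positivity condition on the curvature. S.~Tachibana \cite{Tachibana} treated positive curvature operator, and S.~Brendle \cite{Brendle} showed that a compact Einstein manifold with positive isotropic curvature is a space form. The latter result covers strictly $1/4$-pinched metrics. For recent refinements of Tachibana's theorem, see \cite{Li-Petersen}.

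A second approach uses the volume. If $\Ric_g = (n-1) \, g$, then Bishop's theorem gives
\[\Theta(M) := \frac{\vol(M,g)}{\vol(S^n)} \leq 1.\]
S.~Honda and I.~Mondello \cite{Honda-Mondello} proved that $M$ is the round sphere if $\Theta(M) > 1 - \varepsilon(n)$. This is the compact counterpart of M.~Anderson's gap theorem \cite{Anderson} for Ricci flat manifolds. Both results rest on compactness arguments in a fixed dimension, and the problem is to find the optimal constants (see \cite{Honda-Mondino}). M.~Gursky \cite{Gursky} obtained an explicit gap for Einstein metrics on $S^4$, and C.~Li, M.~Miao, and K.~Zhang \cite{Li-Miao-Zhang} found the sharp gap below $\mathbb{CP}^m$ among K\"ahler manifolds. For minimal hypersurfaces in spheres, the corresponding problem is the Solomon--Yau conjecture, a proof of which was announced in \cite{OpenAI}. Earlier, T.~Ilmanen and B.~White \cite{Ilmanen-White} had found the optimal dimension-independent density bound $\sqrt{2}$ for topologically nontrivial area-minimizing hypercones.

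We determine the optimal constant for Einstein manifolds of large dimension with bounded curvature. The bound is arbitrary, and no sign is imposed on the curvature.

\begin{theorem}
\label{main.theorem}
Given $\Lambda > 0$ and $\varepsilon > 0$, there is an integer $N$ with the following property. Let $(M,g)$ be a compact, connected Einstein manifold of dimension $n \geq N$ with $\Ric_g = (n-1) \, g$ and sectional curvatures in $[-\Lambda,\Lambda]$. If
\[\vol(M,g) \geq \Big ( \sqrt{\tfrac{2}{e}} + \varepsilon \Big ) \vol(S^n),\]
then $(M,g)$ is isometric to the round sphere.
\end{theorem}

The constant $\sqrt{2/e} = 0.8577\ldots$ is sharp for every $\Lambda > 2$. Indeed, by Stirling's formula, the round $m$-sphere with Einstein constant $\rho$ has volume $(2\pi e/\rho)^{m/2} (\sqrt{2/e} + o(1))$. Hence $\Theta(S^m \times S^m) \to \sqrt{2/e}$, while the sectional curvatures of this product lie in $[0,2+o(1)]$. The same number is the limit of the Gaussian densities of round spheres in the sense of \cite{Cao-Hamilton-Ilmanen}.

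Theorem \ref{main.theorem} is derived from a quantization law for the Weyl tensor $W$. For a symmetric two-tensor $A$ and a two-form $\omega$, put
\begin{align*}
\Phi(A)_{ijkl} &= A_{ik} A_{jl} - A_{il} A_{jk}, \\
\Psi(\omega)_{ijkl} &= 2 \, \omega_{ij} \omega_{kl} + \omega_{ik} \omega_{jl} - \omega_{il} \omega_{jk}.
\end{align*}
These are the terms which occur in the Gauss equation and in O'Neill's formula. We write $\E$ for the average over $M$, and $|T|^2$ for the sum of the squares of all components of a tensor $T$.

\begin{theorem}
\label{quantization}
Consider a sequence of compact, connected Einstein manifolds with dimensions $n \to \infty$, with $\Ric_g = (n-1) \, g$, and with sectional curvatures in $[-\Lambda,\Lambda]$. Assume that $n^{-2} \, \E |W|^2$ is bounded. After passing to a subsequence, there are integers $\kappa,\ell \geq 0$ and positive integers $u_1,\hdots,u_\kappa$ such that, outside a set of volume $o(\vol(M))$, we have
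\[\Big | W - \sum_{\alpha=1}^\kappa \Phi(A_\alpha) - \sum_{\beta=1}^\ell \Psi(\omega_\beta) \Big | = o(n).\]
Here the $A_\alpha$ are trace-free symmetric tensors and the $\omega_\beta$ are two-forms. They are mutually orthogonal, have uniformly bounded operator norms, and satisfy $|A_\alpha|^2 = u_\alpha n$ and $|\omega_\beta|^2 = n$. Moreover,
\[\E \, \Big | n^{-2} \, |W|^2 - \Big ( 2 \sum_{\alpha=1}^\kappa u_\alpha^2 + 6\ell \Big ) \Big | \to 0.\]
If $\kappa = \ell = 0$, then all but finitely many of the manifolds have constant curvature.
\end{theorem}

The last assumption of Theorem \ref{quantization} holds whenever $\Theta(M)$ stays away from zero (Proposition \ref{large.Weyl}). The theorem shows that $n^{-2} \, |W|^2$ is asymptotically a constant even integer. Every nonnegative even integer occurs, since a product of $\kappa+1$ spheres of the same dimension gives $2\kappa$. The spaces $\mathbb{CP}^m$ and $\mathbb{HP}^m$ have $\kappa = 0$, with $\ell = 1$ and $\ell = 3$ respectively. The curvature bound cannot be dropped here, as $S^4 \times S^{n-4}$ gives the limit $8/3$. One may compare this with Chern's conjecture on minimal hypersurfaces in spheres, and with the problem of the smallest nonzero Weyl tensor of an Einstein metric, which is studied in \cite{Poljsak}.

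Our results are asymptotic, and we do not compute $N$. They do not settle the volume problem in a fixed dimension, or without a curvature bound. We also do not know whether an integer $u_\alpha \geq 2$ actually occurs.

The proof goes as follows. We start from the elliptic equation for the curvature tensor which underlies \cite{Tachibana} and \cite{Brendle}. In place of the maximum principle, we use estimates which are independent of the dimension. They are modelled on the calculus of smooth functionals on Gaussian space (see \cite{Nualart}), and rely on the hypercontractivity theorem of Bakry and \'Emery \cite{Bakry-Emery}.

The second Bianchi identity then forces the eigenvalues of $W/(n-1)$, acting on two-tensors, to be almost constant. An eigentensor with limiting eigenvalue $u \neq 0$ behaves like a Hermite polynomial of degree $u-1$, so $u$ is an integer. On two-forms, only $u=1$ is possible.

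Finally, we compute the loss in Bishop's inequality caused by each eigentensor. A two-form produces conjugate points near distance $\pi/2$, and makes the volume ratio tend to zero. A symmetric eigentensor with $u=1$ contributes the factor $\sqrt{2/e}$. If there is one with $u \geq 2$, the volume ratio is smaller than $\sqrt{2/e}$.

\section{Preliminary results}

From now on, $(M,g)$ is a compact, connected Einstein manifold of dimension $n \geq 4$ with $\Ric_g = \rho \, g$, where $\rho = n-1$, and with sectional curvatures in $[-\Lambda,\Lambda]$. Constants $C$ may depend on $\Lambda$, on exponents, and on the number of indices of the tensors involved, but not on $n$ or $M$. We use orthonormal frames and sum over repeated indices. Operator norms are denoted by $\|\cdot\|$, and $L^q$-norms refer to the normalized volume measure.

Our sign convention is such that $R = W + \Phi(g)$. We put
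\[w = \rho^{-1} W, \qquad \cR = \rho^{-1} R, \qquad D = \rho^{-1/2} \nabla, \qquad L = D_i D_i,\]
and $\delta T = D_i T_{i \cdots}$. The tensor $w$ is trace-free and divergence-free, and satisfies the second Bianchi identity. The identity $\Delta R + Q(R) = 2\rho R$ (see \cite{Brendle}, Proposition 3) becomes
\begin{equation}
\label{pde}
Lw + Q(w) = 2w,
\end{equation}
where
\[Q(w)_{ijkl} = w_{ijpq} w_{klpq} + 2 \, w_{ipkq} w_{jplq} - 2 \, w_{iplq} w_{jpkq}.\]

Let $a$ be the symmetric operator on two-tensors with matrix $a_{ij,kl} = w_{ikjl}$. It preserves symmetric tensors and two-forms, and annihilates $g$. We write $a = s + b$, where $s$ vanishes on two-forms and $b$ vanishes on symmetric tensors. The first Bianchi identity gives $b_{ij,kl} = \frac{1}{2} \, w_{ijkl}$, hence $|s|^2 = \frac{3}{4} \, |w|^2$. Equation (\ref{pde}) reads
\begin{equation}
\label{pde.a}
La = 2a - 2a^2 - r, \qquad r_{ij,kl} = 4 \, (b^2)_{ik,jl} - 2 \, (a^2)_{il,kj}.
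\end{equation}

We need two further norms on four-tensors. Let $\|T\|_{(1)}$ be the largest norm of a three-tensor obtained by inserting a unit vector into one slot of $T$. There are three ways to split the indices into two pairs, and each turns $T$ into an operator on two-tensors. Let $\|T\|_{(2)}$ be the largest of the three operator norms. The dual norm $\|T\|_{(2)}^*$ is bounded by the trace norm of any one of these operators.

\begin{lemma}
\label{algebra}
Every two-tensor $x$ satisfies $\|ax\| \leq C n^{-1/2} |x|$. Moreover, $\|w\|_{(2)} \leq C$, $\|r\| \leq C n^{-1/6} (|w| + |w|^2)$, and
\begin{gather*}
|Q(w)| \leq C \min \{|w|,|w|^2\}, \\
\|Q(w)\|_{(1)} \leq C n^{-1/2} |w|, \qquad \|Q(w)\|_{(2)}^* \leq C |w|^2.
\end{gather*}
\end{lemma}

\textbf{Proof.}
By polarization, $|W(X,Y,Z,U)| \leq C$ for unit vectors. Thus $|w(X,\cdot,Y,\cdot)| \leq C n^{-1/2}$, which gives the first claim. It follows that $\|a\| \leq C$. The other two operators associated with $w$ are $2b$ and, up to sign and a transposition, $a$. Hence $\|w\|_{(2)} \leq C$.

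Write $a^2 = \sum \sigma_\alpha^2 \, x_\alpha \otimes x_\alpha$, where the $x_\alpha$ are orthonormal eigentensors of $a$, each symmetric or skew. Then $|\sigma_\alpha| \, \|x_\alpha\| \leq C n^{-1/2}$. For a unit vector $X$, we obtain
\[|a^2(X,\cdot,\cdot,\cdot)|^2 \leq \sum \sigma_\alpha^4 \, \|x_\alpha\|^2 \leq C n^{-1} |w|^2.\]
The same holds in the other slots, and for $b^2$. Since $a^2$ and $b^2$ have trace norm at most $|w|^2$, the estimates for $Q(w)$ follow.

It remains to bound $r$. If the indices of $x_\alpha \otimes x_\alpha$ are paired in one of the two other ways, the resulting operator has norm at most $\|x_\alpha\|^2$. There are at most $\eta^{-2} |w|^2$ terms with $|\sigma_\alpha| > \eta$, and they contribute at most $C \eta^{-2} n^{-1} |w|^2$ to $\|r\|$. The remaining terms form a tensor of norm at most $C \eta |w|$. Take $\eta = n^{-1/6}$. \\

We write the Ricci identity as $[D_p,D_m] T = \cR_{pm} \cdot T$. Since $\cR$ is divergence-free and has Ricci tensor $g$, we have
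\begin{align}
D_p D_m S_p &= D_m \delta S + S_m + \cR_{pm} \cdot S_p, \label{comm.1} \\
L D_m T &= D_m L T + D_m T + 2 \, \cR_{pm} \cdot D_p T. \label{comm.2}
\end{align}
Here $\cR_{pm}$ acts on the indices which are not displayed. In $\cR_{pm} \cdot S_p$, two indices of $\cR$ are contracted with $S$. As $\|\cR\|_{(2)} \leq C$, this term has norm at most $C|S|$.

\begin{proposition}
\label{estimates}
Let $2 \leq q < \infty$.
\begin{itemize}
\item[(i)] We have $\|w\|_{L^q} + \|Dw\|_{L^2} \leq C \|w\|_{L^2}$. Moreover, either $w = 0$ or $\|w\|_{L^2} \geq 1/C$.
\item[(ii)] The function $\|w\|_{(1)}$ has $L^q$-norm at most $C n^{-1/2} \|w\|_{L^2}$, and the function $\|w\|_{(2)}^*$ has $L^q$-norm at most $C \|w\|_{L^2}^2$.
\item[(iii)] Each $\|D^m w\|_{L^q}$ is bounded in terms of $m$, $q$, $\Lambda$, and $\|w\|_{L^2}$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
The operator $L$ is the Laplacian of the metric $\rho g$, which has Einstein constant $1$. By \cite{Bakry-Emery}, we have $\|e^{tL} f\|_{L^q} \leq \|f\|_{L^2}$ for all functions $f$ when $e^{2t} \geq q-1$. Suppose that a tensor field satisfies $|LT| \leq C_0 |T| + f$. Kato's inequality gives
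\[|T| \leq e^{C_0 t} \, e^{tL} |T| + \int_0^t e^{C_0 \tau} \, e^{\tau L} f \, d\tau,\]
hence
\begin{equation}
\label{hyper}
\|T\|_{L^q} \leq C(C_0,q) \, (\|T\|_{L^2} + \|f\|_{L^q}).
\end{equation}
Since $|Lw| \leq C|w|$, the first part of (i) follows from (\ref{hyper}) and an integration by parts. The second part follows from
\[2 \, \E |w|^2 \leq \E \langle Q(w),w \rangle \leq C \, \E |w|^3 \leq C \|w\|_{L^2}^3.\]

To prove (ii), write $w = \int_0^\infty e^{-2t} \, e^{tL} Q(w) \, dt$. On tensors, $e^{tL}$ is an average of parallel transports along Brownian paths. Therefore, any $O(n)$-invariant norm $\nu$ satisfies $\nu(e^{tL} T) \leq e^{tL} \nu(T)$. This gives $\|\nu(w)\|_{L^q} \leq \frac{1}{2} \|\nu(Q(w))\|_{L^q}$, and Lemma \ref{algebra} applies.

For (iii), differentiate (\ref{pde}) and use (\ref{comm.2}). Whenever $D^m w$ is multiplied by $w$ or $\cR$, two indices of the latter are contracted with $D^m w$. Thus,
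\[|L D^m w| \leq C \, |D^m w| + C \sum_{0<j<m} |D^j w| \, |D^{m-j} w|.\]
Given an $L^2$-bound for $D^m w$ and all $L^q$-bounds for the lower derivatives, we obtain $L^q$-bounds for $D^m w$ from (\ref{hyper}). An integration by parts then bounds $D^{m+1} w$ in $L^2$, and the induction continues. \\

\section{The spectrum of the Weyl tensor}

In this section, we fix a sequence of manifolds as in Theorem \ref{quantization}. The index of the sequence is suppressed, and we pass to subsequences freely. Constants may now depend on the sequence.

A sequence $T$ of smooth tensor fields of a fixed type is called \emph{tame} if $\|D^m T\|_{L^q}$ is bounded for every $m \geq 0$ and every $q < \infty$. It is called \emph{negligible} if, in addition, $\|T\|_{L^2} \to 0$. By interpolation, a negligible field tends to zero in every $L^q$ with $q < \infty$. We write $S \approx T$ if $S-T$ is negligible. By Proposition \ref{estimates}, $w$ is tame.

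By a \emph{product} of $S$ and $T$ we mean their tensor product, possibly with some indices of $S$ contracted against indices of $T$. Its norm is at most $|S| \, |T|$. Hence products of tame fields are tame, and are negligible if one factor is. A trace of a tame field need not be tame, so divergences require an argument.

\begin{lemma}
\label{calculus}
If $T$ is tame, then so is $\delta T$. If $T$ is negligible, then so are $DT$ and $\delta T$. If $f$ is a smooth function with $f(0) = 0$, then $f(s)$ and $f(b)$ are tame.
\end{lemma}

\textbf{Proof.}
Using (\ref{comm.1}) and integrating by parts twice, we obtain
\begin{equation}
\label{div}
\E |\delta T|^2 \leq \E |DT|^2 + C \, \E |T|^2.
\end{equation}
By (\ref{comm.1}), $D \delta T$ differs from a divergence of $DT$ by a tame field. Suppose that the divergences of all tame fields are bounded in $L^q$, as is true for $q=2$. Then $D \delta T$ is bounded in $L^q$ as well. For $q' = q + \frac{1}{2}$, an integration by parts gives
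\[\E |\delta T|^{q'} \leq (q'-1) \, \E \big ( |T| \, |\delta T|^{q'-2} \, |D \delta T| \big ).\]
The right-hand side is bounded by H\"older's inequality. Hence $\delta T$ is bounded in every $L^q$, and repeated use of (\ref{comm.1}) shows that it is tame. The second claim follows from $\E |DT|^2 = -\E \langle T,\delta DT \rangle$ and (\ref{div}).

In the last claim we may take $f$ to have compact support, since $\|s\| \leq C$. Clearly, $|f(s)| \leq C|s|$. Writing $f(s) = \int \hat{f}(\tau) \, e^{i\tau s} \, d\tau$ and using Duhamel's formula, we bound $|D^m f(s)|$ by a sum of terms $C \, |D^{m_1} s| \cdots |D^{m_j} s|$. The same applies to $b$. \\

The next lemma is where the second Bianchi identity enters.

\begin{lemma}
\label{Bianchi}
Let $Y$ be tame. Then the following fields are negligible:
\begin{itemize}
\item[(i)] the field $\cR_{pm} \cdot Y$ with $p,m$ free, and any product of $w$ and $Y$ in which exactly one or exactly three indices of $w$ are contracted;
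\item[(ii)] the product $D_m w_{ijkl} \, Y_{ij \cdots}$;
\item[(iii)] any product of $DU$ and $Y$ in which the four indices of $U$ are contracted and the derivative index is free, where $U = f(s)$ or $U = f(b)$ is as in Lemma \ref{calculus}.
\end{itemize}
\end{lemma}

\textbf{Proof.}
The products in (i) have norm at most $\|w\|_{(1)} |Y|$, so they are negligible by Proposition \ref{estimates} (ii). The contribution of $\rho^{-1} \Phi(g)$ to $\cR_{pm} \cdot Y$ has norm at most $C n^{-1/2} |Y|$. This proves (i). By (i) and Lemma \ref{calculus},
\[D_i w_{jmkl} \, Y_{ij \cdots} = D_i (w_{jmkl} \, Y_{ij \cdots}) - w_{jmkl} \, D_i Y_{ij \cdots} \approx 0.\]
The second Bianchi identity expresses the product in (ii) as a sum of two terms of this kind.

In the same way,
\[D_m w_{ijkl} \, Y_{i \cdots} = D_m (w_{ijkl} \, Y_{i \cdots}) - w_{ijkl} \, D_m Y_{i \cdots} \approx 0.\]
The second Bianchi identity now gives $D_m w \otimes Y_{m \cdots} \approx 0$, where only $m$ is contracted. Since $|D_X U| \leq C |D_X w|$ for every vector $X$, we also have $D_m U \otimes Y_{m \cdots} \approx 0$. This holds for every tame field $Y$.

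Let $Z_{mI} = \langle D_m U,Y_I \rangle$ be the product in (iii), where $I$ stands for the free indices of $Y$. Then $Z$ is tame, and
\[|Z|^2 = \sum_I \Big \langle \sum_m Z_{mI} \, D_m U,Y_I \Big \rangle.\]
The first factor is negligible by what we have just shown. Hence so is $Z$. \\

For $j \geq 2$, Lemma \ref{Bianchi} (iii) shows that $D \tr(s^j) = j \langle Ds,s^{j-1} \rangle$ is negligible. By the Poincar\'e inequality $\E (f - \E f)^2 \leq \E |Df|^2$, we may assume that each $\tr(s^j)$ converges in $L^2$ to a constant. By polynomial approximation, the same is then true of $\tr f(s)$ for every continuous function $f$ which vanishes near $0$.

These limits define a measure on $\mathbb{R} \setminus \{0\}$. It is a limit of counting measures, hence a locally finite sum of point masses with integer multiplicities. We call its atoms the \emph{limiting eigenvalues} of $s$. We define those of $b$ in the same way.

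Let $u$ be a limiting eigenvalue of $s$ or of $b$, with multiplicity $d$. Choose a smooth function $0 \leq \psi \leq 1$ which equals $1$ near $u$, and whose support contains neither $0$ nor any other limiting eigenvalue of the same operator. Put $\Pi = \psi(s)^2$ or $\Pi = \psi(b)^2$, respectively. Then $\Pi$ is tame, and
\[\Pi^2 \approx \Pi, \qquad a\Pi \approx u\Pi, \qquad \tr \Pi \to d.\]
The rank of $\Pi$ is at most $C|w|^2$. By Lemma \ref{algebra}, every $x$ in its range is trace-free and satisfies
\begin{equation}
\label{flat}
\|x\| \leq C n^{-1/2} |x|.
\end{equation}

If $T$ has at least two indices, we write $T\Pi$ for the contraction of its last two indices with the first two of $\Pi$. We define
\[\cD_m T = (D_m T) \, \Pi, \qquad T_0 = \Pi, \qquad T_{j+1} = \cD T_j.\]
By Lemma \ref{Bianchi} (iii),
\begin{equation}
\label{orthogonality}
a \, \cD_m \Pi \approx 0, \qquad \Pi \, \cD_m \Pi \approx 0, \qquad \Pi \, (D_p \Pi) \, \cD_m \Pi \approx 0,
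\end{equation}
where $p$ and $m$ are free. If $T$ is tame and $T\Pi \approx T$, then an integration by parts gives
\begin{equation}
\label{adjoint}
\E \langle T,\cD_p \cD_p T \rangle = -\E |\cD T|^2 + o(1).
\end{equation}

\begin{proposition}
\label{eigenvalue.equation}
We have $u \geq 1$, and $u=1$ if $u$ is a limiting eigenvalue of $b$. Moreover,
\[\cD_p \cD_p \Pi \approx (1-u) \, \Pi, \qquad \E |D\Pi|^2 \to 2d(u-1), \qquad \delta \Pi \approx 0.\]
\end{proposition}

\textbf{Proof.}
Differentiate $a\Pi \approx u\Pi$, multiply by $\Pi$ from the right, and use (\ref{orthogonality}). This yields
\begin{equation}
\label{first.derivative}
(D_m a) \, \Pi \approx u \, \cD_m \Pi.
\end{equation}
We take the divergence and multiply by $\Pi$ again. By (\ref{pde.a}) and the bound for $\|r\|$, we have $(La) \, \Pi \approx 2u(1-u) \, \Pi$. Moreover, $a \, \cD\Pi \approx 0$ implies $(D_m a) \, \cD_m \Pi \approx -a \, \cD_m \cD_m \Pi$. Consequently,
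\begin{equation}
\label{second.derivative}
(a+u) \, \cD_m \cD_m \Pi \approx 2u(1-u) \, \Pi.
\end{equation}
Pairing with $\Pi$ and using (\ref{adjoint}), we obtain $\E |\cD\Pi|^2 \to d(u-1)$. In particular, $u \geq 1$.

This holds for all limiting eigenvalues of $s$ and $b$. Hence $a \geq -\frac{1}{2}$ outside a set whose measure tends to zero. There we may invert $a+u$ in (\ref{second.derivative}), and we conclude that $\cD_m \cD_m \Pi \approx (1-u) \, \Pi$.

Next, $D\Pi \approx (D\Pi) \Pi + \Pi (D\Pi)$. The two terms are adjoint to each other, and are asymptotically orthogonal by (\ref{orthogonality}). Thus $\E |D\Pi|^2 \to 2d(u-1)$. If $u$ is a limiting eigenvalue of $b$, then $(Da) \Pi = (Db) \Pi \approx 0$ by Lemma \ref{Bianchi} (ii). In this case (\ref{first.derivative}) gives $\cD\Pi \approx 0$, so that $u=1$.

Finally, since $\delta a = 0$, the field $\delta(a\Pi)$ is a product of $w$ and $D\Pi$ in which three indices of $w$ are contracted. Therefore, $u \, \delta\Pi \approx 0$. \\

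\begin{proposition}
\label{integrality}
Every limiting eigenvalue is an integer.
\end{proposition}

\textbf{Proof.}
Let $S$ be tame with $S\Pi \approx S$. By definition of $\cD$,
\[\cD_p \cD_m S - \cD_m \cD_p S = ([D_p,D_m] S) \, \Pi^2 + (D_m S) \, \cD_p \Pi - (D_p S) \, \cD_m \Pi.\]
Substituting $DS \approx (DS) \Pi + S \, D\Pi$ and using (\ref{orthogonality}), we see that the last two terms are negligible. This remains true if $p$ is contracted with the first index of $S$, provided that this is not one of its last two indices. In that case we use $\delta S \approx (\delta S) \Pi + S_p \, D_p \Pi$ for the last term.

Now let $T$ be tame with $T\Pi \approx T$. Taking $S=T$ and using Lemma \ref{Bianchi} (i), we get $\cD_p \cD_m T \approx \cD_m \cD_p T$. By Lemma \ref{calculus}, it follows that
\[\cD_p \cD_p \cD_m T \approx \cD_p \cD_m \cD_p T.\]
Next we take $S_p = \cD_p T$ and contract. Since $\delta \cR = 0$,
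\[\cR_{pm} \cdot S_p = \big ( D_p (\cR_{pm} \cdot T) \big ) \, \Pi + (D_p T) \, (\cR_{pm} \cdot \Pi) \approx 0.\]
Hence (\ref{comm.1}) gives
\[\cD_p \cD_p \cD_m T \approx \cD_m \cD_p \cD_p T + \cD_m T.\]
By induction, $\cD_p \cD_p T_j \approx (j+1-u) \, T_j$. In view of (\ref{adjoint}), this implies
\[\E |T_j|^2 \to d \, (u-1) (u-2) \cdots (u-j)\]
for every $j \geq 1$. If $u \geq 1$ were not an integer, this limit would be negative for $j = \lfloor u \rfloor + 1$. \\

In particular, there are only finitely many limiting eigenvalues, and we choose the corresponding functions $\psi$ with disjoint supports. Let $\Pi_u$ belong to the limiting eigenvalue $u$ of $s$, and put $U = \sum_u u \, \Pi_u$. Let $\Pi_*$ belong to the limiting eigenvalue of $b$, with $\Pi_* = 0$ if there is none. We define an algebraic curvature tensor by
\[w^0_{ijkl} = U_{ik,jl} - U_{il,jk} + 2 \, (\Pi_*)_{ij,kl} + (\Pi_*)_{ik,jl} - (\Pi_*)_{il,jk}.\]

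\begin{proposition}
\label{decomposition}
We have $w \approx w^0$ and $|w|^2 - 2 \, |U|^2 - 6 \, |\Pi_*|^2 \to 0$ in $L^1$.
\end{proposition}

\textbf{Proof.}
By (\ref{flat}), pairing the indices of $U$ or $\Pi_*$ in one of the two other ways gives an operator of norm at most $C n^{-1} |w|^2$. Hence the operator with matrix $w^0_{ikjl}$ differs from $U + \Pi_*$ by at most this amount in operator norm. Moreover, $\|a - U - \Pi_*\|$ is bounded and tends to zero in measure. Thus $\|w - w^0\|_{(2)} \to 0$ in $L^2$.

On the other hand, $\|w - w^0\|_{(2)}^*$ is bounded in $L^2$ by Proposition \ref{estimates} (ii). The first claim follows from
\[|w-w^0|^2 \leq \|w-w^0\|_{(2)} \, \|w-w^0\|_{(2)}^*.\]
By the same duality, terms in $w^0$ with different pairings of the indices are asymptotically orthogonal. Since $\langle U,\Pi_* \rangle = 0$, the second claim follows. \\

\section{Volume estimates}

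For a unit vector $v$, let $\gamma$ be the geodesic with $\gamma'(0) = v$. We work in a parallel frame along $\gamma$, and put $V(t) = W(\cdot,\gamma',\cdot,\gamma')$. In this section, $\E$ also denotes the average over the unit tangent bundle. This average is invariant under the geodesic flow.

We will use two standard formulas. If $B$ is a symmetric tensor with two or three indices and $\xi$ is a standard Gaussian vector, then the second moment of $B(\xi,\hdots,\xi)$ equals
\begin{equation}
\label{moments}
2 \, |B|^2 + (\tr B)^2 \qquad \text{or} \qquad 6 \, |B|^2 + 9 \, |\tr B|^2,
\end{equation}
respectively. For averages over the unit sphere, one divides by $n(n+2)$ or $n(n+2)(n+4)$.

Let $t_n = \frac{\pi}{2} - n^{-1/4}$, and define
\[G_n(t) = \frac{\sin t \, \sin(t_n-t)}{\sin t_n}, \qquad G(t) = \sin t \cos t.\]
Suppose that the cut distance of $\gamma$ exceeds $t_n$. We write the shape operator of the geodesic sphere of radius $t$ as $\cot t + Z(t)$ on $(\gamma')^\perp$, extend $Z$ by $Z\gamma' = 0$, and put
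\[H(v) = \int_0^{t_n} G_n \, |Z|^2 \, dt.\]
For all other unit vectors, we put $H(v) = \infty$.

\begin{lemma}
\label{Riccati}
For every point $x \in M$, the ratio $\Theta(M)$ is at most the average of $e^{-H}$ over the unit sphere in $T_x M$, up to an error which depends only on $n$ and tends to zero. Moreover, if $H(v) < \infty$ and $Y(t)$ is a smooth family of symmetric matrices with compact support in $(0,t_n)$, then
\begin{equation}
\label{duality}
H = \int_0^{t_n} \Big ( \tr \big ( (G_n - Y) Z^2 \big ) + \langle Y' - 2 \cot t \; Y,Z \rangle - \langle Y,V \rangle \Big ) \, dt.
\end{equation}
\end{lemma}

\textbf{Proof.}
The Riccati equation reads
\[Z' + 2 \cot t \; Z + Z^2 + V = 0.\]
Pairing with $Y$ and integrating by parts gives (\ref{duality}). Let $\theta(t) \sin^{n-1} t$ be the volume element in polar coordinates, extended by zero beyond the cut distance. Then $(\log \theta)' = \tr Z$. Since $\tr V = 0$, we have $(\sin^2 t \, \tr Z)' = -\sin^2 t \, |Z|^2$. Hence $\theta$ is nonincreasing, and two integrations give $\theta(t_n) = e^{-H}$. The first claim follows because the normalized measure $\sin^{n-1} t \, dt$ on $[0,\pi]$ gives mass $o(1)$ to $[0,t_n]$. \\

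\begin{proposition}
\label{large.Weyl}
If $n \to \infty$ and $\|w\|_{L^2} \to \infty$, with $\Lambda$ fixed, then $\Theta(M) \to 0$.
\end{proposition}

\textbf{Proof.}
Let $\mu = \|w\|_{L^2}$. Since all traces of $Dw$ vanish, (\ref{moments}) and Proposition \ref{estimates} give $\E |V'|^2 \leq C\mu^2$. As $\|w\|_{L^4} \leq C\mu$, the set where $|w| \geq \mu/2$ has measure at least $1/C$. By Markov's inequality, this set contains a point $x$ at which the average of $\int_0^1 |V'|^2 \, dt$ over unit vectors $v \in T_x M$ is at most $C\mu^2$.

The quartic polynomial $|W(\cdot,\xi,\cdot,\xi)|^2$ on $T_x M$ has Gaussian mean $\frac{3}{2} |W|^2$. By the inequality of Carbery and Wright \cite{Carbery-Wright}, a nonnegative quartic polynomial is less than $\epsilon$ times its mean with Gaussian probability at most $C \epsilon^{1/4}$. Fix $\eta,t_0 \in (0,1)$. It follows that, outside a set of unit vectors of measure at most $C \eta^{1/2} + C t_0 \eta^{-2} + o(1)$, we have
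\[|V(0)| \geq \eta\mu, \qquad |V(t) - V(0)| \leq \tfrac{1}{2} \, \eta\mu \quad \text{for } 0 \leq t \leq t_0.\]

For such $v$, apply (\ref{duality}) to $Y = -\lambda \varphi(t) V(0)$, where $\varphi \geq 0$ is a fixed nonzero bump function supported in $(0,t_0)$. Since $\|V(0)\| \leq \Lambda+1$, we have $\|Y\| \leq G_n/2$ if $\lambda > 0$ is small. Completing the square gives
\[H \geq (c_1 \lambda - c_2 \lambda^2) \, |V(0)|^2,\]
where $c_1,c_2 > 0$ depend only on $\varphi$. Hence, for a fixed small $\lambda$, we have $H \to \infty$ uniformly on these vectors. By Lemma \ref{Riccati}, $\limsup \Theta(M) \leq C \eta^{1/2} + C t_0 \eta^{-2}$. Now let $t_0 \to 0$, and then $\eta \to 0$. \\

We return to the sequence considered in Section 3. Fix a limiting eigenvalue $u$ of multiplicity $d$, and let $\Pi$ be the associated tensor. Put $c = -u$ if $u$ belongs to $s$, and $c=3$ if it belongs to $b$. On the unit tangent bundle, we define symmetric tensors
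\[\Xi_{ij} = \rho \, \Pi_{ij,kl} \, v_k v_l, \qquad P_{ik} = \rho \, \Pi_{ij,kl} \, v_j v_l.\]
We write $\Xi(t)$ and $P(t)$ for their values at $\gamma'(t)$. If $u$ belongs to $b$, then $\Xi = 0$.

\begin{lemma}
\label{along.geodesics}
The following statements hold:
\begin{itemize}
\item[(i)] $\|\Xi\| \leq C n^{-1/2} |\Xi|$. If $u$ belongs to $s$, then $\E e^{-\beta |\Xi|^2} \to (1+4\beta)^{-d/2}$ for each $\beta \geq 0$.
\item[(ii)] $P \geq 0$, and $P^2 - P \to 0$ and $\tr P \to d$ in $L^2$.
\item[(iii)] $\langle V,\Xi \rangle - u \, |\Xi|^2 \to 0$ and $\langle V,P \rangle \to cd$ in $L^1$.
\item[(iv)] $\limsup \E |\Xi'|^2 \leq 12 \, d(u-1)$. If $u=1$, then $\E |P'|^2 \to 0$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
The first part of (i) follows from (\ref{flat}). The rank bound for $\Pi$ and (\ref{flat}) also show that all moments of $|\Xi|$ and $|P|$ are bounded. Outside a set whose measure tends to zero, $\Pi = \sum_{\alpha=1}^d x_\alpha \otimes x_\alpha$ with orthonormal $x_\alpha$. There,
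\[\Xi = \sum_\alpha \rho \, x_\alpha(v,v) \, x_\alpha, \qquad P = \rho \sum_\alpha x_\alpha v \otimes x_\alpha v.\]
Suppose that the $x_\alpha$ are symmetric. They are trace-free, and $\|x_\alpha\| \to 0$. Write $v = \xi/|\xi|$ and diagonalize any given linear combination of the $x_\alpha$. Lindeberg's theorem then shows that the variables $\rho \, x_\alpha(v,v)$ converge in law to independent centered Gaussians of variance $2$. This proves (i).

Since $|x_\alpha^T x_\beta| \leq C n^{-1/2}$, formula (\ref{moments}) gives $\rho \, \langle x_\alpha v,x_\beta v \rangle \to \delta_{\alpha\beta}$ in $L^2$. This proves (ii). It also shows that the product of two tensors $P$ which belong to different $\Pi$ tends to zero.

By (\ref{flat}), the Ricci tensor of $w^0$ has norm at most $C n^{-1/2} |w|^2$. Hence Proposition \ref{decomposition} and (\ref{moments}) imply
\[V - \sum_{u'} u' \, (\Xi_{u'} - P_{u'}) - 3 P_* \to 0 \quad \text{in } L^2,\]
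where the subscripts refer to $\Pi_{u'}$ and $\Pi_*$. Different $\Xi_{u'}$ are orthogonal, and $|\langle \Xi,P \rangle| \leq \|\Xi\| \tr P \to 0$ for any two of these tensors. From this we obtain (iii).

Finally, $\Xi'$ and $P'$ are cubic forms in $v$ with coefficients $\rho^{3/2} D\Pi$. The traces which occur in (\ref{moments}) are $0$, $\delta\Pi$, and, for $P'$, the derivative of $\Pi_{ij,kj}$. The tensor $\Pi_{ij,kj}$ is a product of two tame fields, because $\Pi$ was chosen as a square. By (\ref{flat}), it is negligible. So is $\delta\Pi$. Thus $\E |\Xi'|^2$ and $\E |P'|^2$ are at most $6 \, \E |D\Pi|^2 + o(1)$, and (iv) follows from Proposition \ref{eigenvalue.equation}. \\

For functions $y$ and $\eta$ on $[0,\frac{\pi}{2}]$, we define
\begin{align*}
I(y) &= \int_0^{\pi/2} \Big ( -cy - \frac{(y' - 2y \cot t)^2}{4(G-y)} \Big ) \, dt, \\
J(\eta) &= \int_0^{\pi/2} \Big ( u \eta \, |\Xi|^2 - \frac{|(\eta \, \Xi)'|^2}{4G} \Big ) \, dt.
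\end{align*}
Note that $I(y)$ is a number, whereas $J(\eta)$ is a function of $v$.

\begin{lemma}
\label{test}
Let $y$ and $\eta$ be smooth functions which vanish to second order at both endpoints, and suppose that $y < G$ in the interior. If $u \neq 1$, assume that $y=0$. Then
\[\limsup \Theta(M) \leq \limsup \E \exp \big ( -\max \{0,d \, I(y) + J(\eta)\} \big ).\]
\end{lemma}

\textbf{Proof.}
Cutting off $y$ and $\eta$ near the endpoints changes $I$ by an arbitrarily small amount. It changes $J$ by an arbitrarily small amount in $L^1$, uniformly along the sequence, since $\E |\Xi|^2$ and $\E |\Xi'|^2$ are bounded. We may therefore assume that both functions have compact support in $(0,\frac{\pi}{2})$. Put
\[z = -\frac{y' - 2y \cot t}{2(G-y)}, \qquad Z_1 = \frac{(\eta \, \Xi)' - 2 \cot t \; \eta \, \Xi}{2G},\]
and
\[Y = yP - \eta \, \Xi, \qquad Z_0 = zP + Z_1.\]

In the rest of the proof, $o(1)$ denotes a function of $v$ which tends to zero in probability. By Lemma \ref{along.geodesics}, we have $\sup_t \|\Xi(t)\| = o(1)$. If $u=1$, then moreover $\sup_t \|P(t)\| = 1 + o(1)$, and $\Xi'$ and $P'$ are $o(1)$ in $L^2(dt)$. In particular, $Y \leq G_n$ with probability tending to $1$. When this holds, we have $\tr \big ( (G_n-Y)(Z-Z_0)^2 \big ) \geq 0$, and (\ref{duality}) gives
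\begin{equation}
\label{lower.bound}
H \geq \int \Big ( \langle F,Z \rangle - \langle Y,V \rangle - \tr \big ( (G_n-Y) Z_0^2 \big ) \Big ) \, dt,
\end{equation}
where
\[F = Y' - 2 \cot t \; Y + (G_n-Y) Z_0 + Z_0 (G_n-Y).\]
By the choice of $z$ and $Z_1$,
\begin{align*}
F &= yP' + 2yz \, (P-P^2) - y \, (PZ_1 + Z_1 P) \\
&\quad + \eta \, (\Xi Z_0 + Z_0 \Xi) + 2 \, (G_n-G) \, Z_0.
\end{align*}
Each term is $o(1)$ in $L^2(dt)$. For the third one, note that $y \neq 0$ forces $u=1$, so that $Z_1$ is then a bounded multiple of $\Xi$ up to an error which is $o(1)$ in $L^2(dt)$. Since $F$ is supported in a fixed compact subset of $(0,\frac{\pi}{2})$, the first term in (\ref{lower.bound}) is at most $o(1) \sqrt{H}$ in absolute value.

By Lemma \ref{along.geodesics}, the other two terms add up to
\[d \int \big ( -cy - (G-y) z^2 \big ) \, dt + \int \big ( u\eta \, |\Xi|^2 - G \, |Z_1|^2 \big ) \, dt + o(1).\]
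The first integral is $I(y)$. The second one is $J(\eta)$, because
\[G \, |Z_1|^2 = \frac{|(\eta \, \Xi)'|^2}{4G} - \frac{1}{2} \Big ( \frac{\eta^2 \, |\Xi|^2}{\sin^2 t} \Big )'.\]
As $J(\eta)$ is bounded in $L^1$, we conclude that $H \geq d \, I(y) + J(\eta) - o(1)$. The assertion follows by averaging the first statement of Lemma \ref{Riccati} over $x$. \\

\begin{proposition}
\label{volume}
Let $u$ be a limiting eigenvalue of multiplicity $d$.
\begin{itemize}
\item[(i)] If $u$ belongs to $b$, then $\Theta(M) \to 0$.
\item[(ii)] If $u$ belongs to $s$ and $u=1$, then $\limsup \Theta(M) \leq (2/e)^{d/2}$.
\item[(iii)] If $u$ belongs to $s$ and $u \geq 2$, then $\limsup \Theta(M) \leq 0.852$.
\end{itemize}
\end{proposition}

\textbf{Proof.}
In each case we apply Lemma \ref{test}. All integrals are taken over $[0,\frac{\pi}{2}]$.

\textit{Case 1:} $u$ belongs to $b$. Then $u=1$ and $c=3$. Take $\eta=0$ and $y = -\lambda \sin^2 2t$ with $\lambda > 0$. We have $y' - 2y \cot t = -2y \tan t$ and $\int (3 - \tan^2 t) \sin^2 2t \, dt = 0$. Therefore,
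\[I(y) = \int \frac{G \, |y|}{G+|y|} \, \tan^2 t \, dt.\]
As $\lambda \to \infty$, this tends to $\int G \tan^2 t \, dt = \infty$.

\textit{Case 2:} $u$ belongs to $s$ and $u=1$. Then $c=-1$. Take
\[y = G - t \Big ( 1 - \frac{2t}{\pi} \Big ), \qquad \eta = \int_0^t \Big ( \frac{\pi}{4} - \tau \Big ) \sin 2\tau \, d\tau.\]
The function $z = \frac{1}{t} - \cot t$ satisfies
\[z' + 2z \cot t + z^2 = 1, \qquad y' - 2y \cot t = -2(G-y) z.\]
Multiplying the first equation by $y$ and integrating, we find $I(y) = \int G z^2 \, dt$. Multiplying it by $G$ and using $G' - 2G \cot t = -1$, we obtain
\[I(y) = \int (G - z) \, dt = \frac{1}{2} - \log \frac{\pi}{2}.\]
Moreover,
\[\int \eta \, dt = \int \frac{(\eta')^2}{2G} \, dt = \int \Big ( \frac{\pi}{4} - t \Big )^2 \sin 2t \, dt = \frac{\pi^2-8}{16}.\]
Since $\E |\Xi'|^2 \to 0$, it follows that $J(\eta) - \frac{\pi^2-8}{32} \, |\Xi(0)|^2 \to 0$ in $L^1$. By Lemma \ref{along.geodesics} (i),
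\[\limsup \Theta(M) \leq \Big ( \frac{\pi}{2\sqrt{e}} \Big )^d \Big ( \frac{\pi^2}{8} \Big )^{-d/2} = \Big ( \frac{2}{e} \Big )^{d/2}.\]

\textit{Case 3:} $u$ belongs to $s$ and $u \geq 2$. Take $y=0$ and $\eta = \alpha \sin^2 2t$, where $\alpha = 1/(5du)$. An integration by parts gives $J(\eta) = J_1 - J_2$, where
\[J_1 = \int (\alpha u \sin^2 2t - 4\alpha^2 \sin^3 2t) \, |\Xi|^2 \, dt, \qquad J_2 = \frac{\alpha^2}{2} \int \sin^3 2t \; |\Xi'|^2 \, dt.\]
The weight in $J_1$ is nonnegative, with total mass $\beta = \frac{\pi}{4} \alpha u - \frac{8}{3} \alpha^2$. Note that
\[4\beta d = \frac{\pi}{5} - \frac{32}{75 \, du^2} \geq \frac{\pi}{5} - \frac{8}{75} > 0.52.\]
Jensen's inequality and Lemma \ref{along.geodesics} (i) imply
\[\limsup \E e^{-J_1} \leq (1+4\beta)^{-d/2} \leq (1+4\beta d)^{-1/2} < 0.812.\]
By Lemma \ref{along.geodesics} (iv),
\[\limsup \E J_2 \leq 4\alpha^2 d(u-1) = \frac{4(u-1)}{25 \, du^2} \leq 0.04.\]
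Since $\exp(-\max\{0,J_1-J_2\}) \leq e^{-J_1} + J_2$, the claim follows. \\

\section{Proof of the main theorem}

We now combine the results of the last two sections. \\

\textbf{Proof of Theorem \ref{quantization}.}
List the limiting eigenvalues of $s$, with multiplicity, as $u_1,\hdots,u_\kappa$. They are positive integers by Propositions \ref{eigenvalue.equation} and \ref{integrality}. Let $\ell$ be the multiplicity of $1$ as a limiting eigenvalue of $b$. Outside a set whose measure tends to zero, we have
\[U = \sum_{\alpha=1}^\kappa u_\alpha \, x_\alpha \otimes x_\alpha, \qquad \Pi_* = \sum_{\beta=1}^\ell x_\beta' \otimes x_\beta',\]
where the $x_\alpha$ and $x_\beta'$ are orthonormal eigentensors of $a$. Put $A_\alpha = \sqrt{u_\alpha n} \, x_\alpha$ and $\omega_\beta = \sqrt{n} \, x_\beta'$. These tensors have bounded operator norms by (\ref{flat}), and
\[n \, w^0 = \sum_\alpha \Phi(A_\alpha) + \sum_\beta \Psi(\omega_\beta).\]
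Both convergence statements now follow from Proposition \ref{decomposition}. If $\kappa = \ell = 0$, then $\|w\|_{L^2} \to 0$. By Proposition \ref{estimates} (i), $w$ vanishes from some point of the sequence on. \\

\textbf{Proof of Theorem \ref{main.theorem}.}
If the theorem fails for some $\Lambda$ and $\varepsilon$, there is a sequence of counterexamples with $n \to \infty$. Since $\Theta(M) > \frac{1}{2}$, each of them is simply connected by Bishop's theorem. Hence none of them has constant curvature.

By Proposition \ref{large.Weyl}, $\|w\|_{L^2}$ is bounded, so Theorem \ref{quantization} applies. It shows that there is at least one limiting eigenvalue. This eigenvalue falls under one of the three cases of Proposition \ref{volume}. Since $0.852 < \sqrt{2/e}$, we obtain $\limsup \Theta(M) \leq \sqrt{2/e}$ along a subsequence. This contradicts our assumption. \\

The proof also identifies the Weyl tensors of almost extremal examples. If $\Theta(M) \to \sqrt{2/e}$ and the curvature is bounded, then Proposition \ref{volume} forces $\kappa=1$, $u_1=1$, and $\ell=0$, exactly as for a product of two large spheres.

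We close with the corresponding result for Ricci flat manifolds, which is a counterpart of the density bound in \cite{Ilmanen-White}.

\begin{corollary}
\label{Ricci.flat}
Given $\Lambda > 0$ and $\varepsilon > 0$, there is an integer $N$ with the following property. Let $(M,g)$ be a complete, connected Ricci flat manifold of dimension $n \geq N$. Suppose that, outside a compact set, the sectional curvatures are bounded in absolute value by $\Lambda \, \text{\rm dist}(o,\cdot)^{-2}$ for some point $o$. If the asymptotic volume ratio is at least $\sqrt{2/e} + \varepsilon$, then $(M,g)$ is isometric to $\mathbb{R}^n$.
\end{corollary}

\textbf{Proof.}
By \cite{Cheeger-Colding}, a tangent cone at infinity is a metric cone. The curvature decay and the injectivity radius estimate of \cite{Cheeger-Gromov-Taylor} show that the convergence to this cone is smooth away from the vertex. Its link $\Sigma$ is therefore a compact Einstein manifold of dimension $n-1$ with Einstein constant $n-2$ and with sectional curvatures in $[1-\Lambda,1+\Lambda]$. It is connected by the splitting theorem, and $\Theta(\Sigma)$ equals the asymptotic volume ratio of $M$. For large $n$, Theorem \ref{main.theorem} shows that $\Sigma$ is the round sphere. Thus the asymptotic volume ratio is $1$, and the equality case of the Bishop--Gromov theorem completes the proof. \\

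The constant in Corollary \ref{Ricci.flat} is again sharp. Indeed, C.~B\"ohm \cite{Bohm} constructed complete Ricci flat metrics on $\mathbb{R}^{m+1} \times S^m$ which are asymptotic to the cone over $S^m \times S^m$.

\end{document}
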